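# Existence of inviscid starting vortices at infinite protruding corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider incompressible inviscid flow around an infinite wedge with solid angle below $45^\circ$, including the flat plate. The flow is started impulsively or by a power law in time. The irrotational solution violates the Kutta condition. We prove that there is a self-similar weak solution with the same data that satisfies the Kutta condition in its usual integral form. Its vorticity is a nonzero finite measure of one sign, carried by a curve issuing from the corner. Thus a slip-condition solid can create a vortex sheet in an initially irrotational fluid with zero viscosity.

## 1 Introduction and related work

We consider unsteady planar flow past a sharp edge. When a wing is set in motion, a vortex sheet leaves its trailing edge and forms the *starting vortex*. The circulation left behind on the wing produces lift. Prandtl [16] proposed in 1922 that this can be described without viscosity. For small times the edge looks like an infinite wedge, and the Euler equations should have a self-similar solution in which the shed vorticity cancels the corner singularity of the irrotational flow. This cancellation is the *Kutta condition*.

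Approximate solutions were found by Kaden [12], Anton [1] and Rott [18]. Pullin [17] computed the self-similar sheets numerically; see also Krasny [13]. To our knowledge existence has not been proved in any class of solutions.

Elling [7, 8] proved that certain steady problems with protruding corners have no subsonic irrotational solutions. He observed that some of them do have solutions with a vortex sheet, and interpreted this as inviscid generation of vorticity. In a steady flow, however, the sheet is present at all times. Whether an irrotational fluid can develop one is Prandtl's problem.

We solve that problem in the class of weak vortex sheet solutions, for every fluid angle in $]\frac74\pi,2\pi]$ and every power-law start with increasing circulation. The construction is not perturbative.

The closest rigorous results concern self-similar flows without boundaries. Elling [6] constructed algebraic spirals near radial vortices, and Shao, Wei and Zhang [20] constructed spiral vortex sheets with many symmetric branches. Logarithmic spirals are treated in [4]. Choi [3] and Hou, Qin, Song and Zhang [11] obtained self-similar solutions for large homogeneous data. In all these flows the vorticity comes from the initial data.

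In domains with corners, the weak solutions of Gérard-Varet and Lacave [10] are irrotational if the data are. Lacave and Zlatoš [14] show that vorticity which is already present can reach a protruding corner. Convex integration can produce rotational flows near walls [2], but it gives neither a vorticity measure nor a Kutta condition.

Our proof has three main ingredients.

1. Under the Kutta condition, a certain moment of the vorticity is produced at a strictly positive rate by every pair of vortices. This prevents the vortex from shrinking into the corner.
2. We approximate the sheet by a single trajectory of a planar vector field. A trajectory is a simple curve, and this yields bounds on its length.
3. A flux argument bounds the velocity on the upstream wall, and hence the total circulation.

We also use vortex blobs (see [13]), the compactness theory of Delort [5, 9, 19], and the wall integrals of Lopes Filho, Nussenzveig Lopes and Xin [15].

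Section 2 contains the equations and Section 3 the theorem. Section 4 proves the moment inequality. Section 5 constructs approximate sheets, which are estimated in Sections 6 and 7. Section 8 passes to the limit.

## 2 Equations

### 2.1 Domain definition

In polar coordinates let
$$\Omega=\{(r,\theta): r>0,\ 0<\theta<\Theta\},\qquad \pi<\Theta\le2\pi .$$
We call $\theta=0$ the *upstream wall* and $\theta=\Theta$ the *lee wall*. Put
$$\lambda=\frac\pi\Theta,\qquad \varphi=\lambda\theta,\qquad \zeta=r^\lambda e^{i\varphi},\qquad h=r^\lambda\sin\varphi,\qquad k=\frac1\pi r^{-\lambda}\sin\varphi .$$
The map $x\mapsto\zeta=\zeta_x$ takes $\Omega$ conformally onto the upper half-plane. The functions $h,k$ are positive and harmonic. The closure $\overline\Omega$ is taken in the $\zeta$-plane, so for $\Theta=2\pi$ the two sides of the plate are distinct.

We also use the coordinate $\log x=\log r+i\theta$, the distance $d(x,y)=|\log x-\log y|$, and its open balls $D(y,a)$.

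### 2.2 Streamfunction formulation

The Dirichlet Green function of $\Omega$ is
$$G(x,y)=\frac1{4\pi}\log\Big(1+\frac{4h(x)h(y)}{|\zeta_x-\zeta_y|^2}\Big).$$
It is invariant under dilations and satisfies
$$\frac{h(x)h(y)}{\pi|\zeta_x-\bar\zeta_y|^2}\le G(x,y)\le\frac{h(x)h(y)}{\pi|\zeta_x-\zeta_y|^2},\qquad \int_{h(x)<b}G(x,y)\,d^2\zeta_x\le b\,h(y). \tag{1}$$
Given a vorticity measure $\omega\geq0$, we define the stream function and velocity by
$$\psi=G\omega-h,\qquad u=-\nabla^\perp\psi,\qquad \nabla^\perp=(-\partial_2,\partial_1). \tag{2}$$
Then $\nabla\cdot u=0$ and $\nabla\times u=\omega$. The slip condition $\psi=0$ holds on both walls. The irrotational flow $u_\infty=\nabla^\perp h$ turns around the corner from the upstream wall to the lee wall, with speed $\lambda r^{\lambda-1}$.

For a test function $f$ set
$$H_f(x,y)=\nabla^\perp f(x)\cdot\nabla_xG+\nabla^\perp f(y)\cdot\nabla_yG,$$
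$$B_f(u)=(u_2^2-u_1^2)\,\partial_{12}f+u_1u_2\,(\partial_{11}f-\partial_{22}f).$$
Suppose $\omega$ is smooth with compact support in $\Omega$, and let $q_0(r),q_1(r)$ be the speeds on the upstream and lee walls. Symmetrization gives
$$\int u\cdot\nabla f\,d\omega=\frac12\iint H_f\,d\omega\,d\omega+\int u_\infty\cdot\nabla f\,d\omega. \tag{3}$$
Integrating $\omega u^\perp=\nabla\cdot(u\otimes u)-\frac12\nabla|u|^2$ against $\nabla^\perp f$ gives
$$\int u\cdot\nabla f\,d\omega=-\int B_f(u)\,dx+\frac12\int\big(q_0^2\,\partial_rf|_{\theta=0}-q_1^2\,\partial_rf|_{\theta=\Theta}\big)dr, \tag{4}$$
provided $\nabla f$ vanishes near $0$ and $\infty$. Otherwise we cut $\Omega$ at an arc $r=\rho$, which adds a term $O(\rho\sup_{r=\rho}|u|^2|\nabla f|)$. Formula (4) also holds for $u-u_\infty$ and its wall speeds.

### 2.3 Self-similar flow

We prescribe the far field $t^mu_\infty$, where $m>-\lambda/2$. The case $m=0$ is the impulsive start. For $m>0$ the fluid is initially at rest. Put
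$$\mu=\frac{1+m}{2-\lambda},\qquad \beta=2\mu-1>0,\qquad v(t,x)=t^{\mu-1}u(x/t^\mu).$$
The choice $\omega=0$ gives $v=t^mu_\infty$. In general the total circulation at time $t$ is $t^\beta\omega(\Omega)$.

A locally square integrable $v$ of this form is a *weak solution* of the Euler equations if
$$\iint v\cdot\partial_tw+v\otimes v:\nabla w\;dx\,dt=0$$
for all smooth divergence-free $w$ with compact support in $]0,\infty[\,\times\,\Omega$. Every such $w$ has a compactly supported stream function. By scaling, it is therefore sufficient that
$$\int(\beta f+\mu\,x\cdot\nabla f)\,d\omega=-\int B_f(u)\,dx\qquad\text{for all }f\in C_c^\infty(\Omega). \tag{5}$$

### 2.4 Kutta condition

By (1), $G(x,y)/h(x)\to k(y)$ as $x\to0$. Hence the coefficient of the singular term $r^\lambda\sin\lambda\theta$ in $\psi$ is $\int k\,d\omega-1$. As in [17], the Kutta condition is that this coefficient vanishes:
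$$\int k\,d\omega=1. \tag{6}$$
It excludes $\omega=0$.

We write $a\lesssim b$ for $a\le Cb$. Positive constants $c,C$ depend only on $\Theta$ and $m$, unless a subscript indicates otherwise.

## 3 Theorem

**Theorem 1.** *Let $\frac74\pi<\Theta\le2\pi$ and $m>-\lambda/2$. There is a finite measure $\omega\ge0$ on $\Omega$, nonzero and with bounded support, such that $v$ is a weak solution of the Euler equations with slip condition and the following hold.*

**(a) Data.** *We have $u-u_\infty=O(r^{-\lambda-1})$ at infinity, and*
$$\beta\int_\Omega|u-u_\infty|^2dx\le(\beta+\lambda\mu)\int h\,d\omega .$$
*In particular $\|v(t)-t^mu_\infty\|_{L^2(\Omega)}=\mathrm{const}\cdot t^\beta\to0$ as $t\searrow0$.*

**(b) Kutta condition.** *Equation (6) holds. Moreover, for some $\sigma>0$ and all $\rho\le1$,*
$$\int_{r<\rho}k\,d\omega\lesssim\rho^\sigma,\qquad \rho^{-2}\int_{r<\rho}|\psi|\,dx\lesssim\rho^{\lambda+\sigma}.$$

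**(c) Vortex sheet.** *There is a continuous curve $Z:\,]0,\infty[\,\to\overline\Omega$, tending to the corner as $\gamma\to\infty$, with*
$$\int f\,d\omega=\int_0^\infty f(Z(\gamma))\,d\gamma\qquad\text{for all } f\in C_c(\Omega).$$
*On the open set $Z^{-1}(\Omega)$ the curve is of class $H^1_{\rm loc}$, hence locally rectifiable.*

**(d) Attachment to the corner.** *We have $\liminf_{\rho\to0}\rho^{-2}\int_{r<\rho}|u|^2dx\gtrsim\omega(\Omega)$. If $\Theta<2\pi$, then every neighbourhood of the corner contains vorticity.*

The proof is completed in Section 8.

For $m\ge0$ the irrotational flow $t^mu_\infty$ has the same initial data and far field as $v$. So the Euler equations in $\Omega$ are not uniquely solvable among flows of locally finite energy whose vorticity is a measure of one sign. For $m=0$, (a) says that the renormalized energy $\frac12\int|u-u_\infty|^2-\int h\,d\omega$ does not exceed that of the irrotational flow.

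*Remark.* We do not prove that the sheet is smooth, that it is free of contact with itself or the walls, or that it rolls up. The Kutta condition is obtained in the form (b), not as a pointwise bound on $u$. Uniqueness under (6) remains open, as do the angles $\Theta\le\frac74\pi$.

From now on $\frac74\pi<\Theta\le2\pi$.

## 4 An increasing moment

**Proposition 2.** *There are $\sigma\in\,]0,\lambda[$ and $a\in\,]\frac12,1]$ such that $f_*=-\frac1{2\lambda^2}r^{2a\lambda}\sin2\varphi$ satisfies $u_\infty\cdot\nabla f_*\ge0$ and, for all $x\ne y$,*
$$H_{f_*}(x,y)+k(y)\,(u_\infty\cdot\nabla f_*)(x)+k(x)\,(u_\infty\cdot\nabla f_*)(y)\gtrsim\frac{k(x)k(y)}{\max\{|x|,|y|\}^{2\sigma}}. \tag{7}$$

For the plate, the limiting choice $a=1$ gives $f_*=-2x_2$. Its moment is the impulse that appears in the classical balance with edge suction.

*Proof.* Let $\alpha=\Theta/\pi-1\in\,]\frac34,1]$. For small $\delta\ge0$ put $a=\alpha-\delta/2$ and $\sigma=\lambda\delta/2$. Let $\ell=\lambda\log r$. In this proof $c=\cos\varphi$ and $s=\sin\varphi$, and primes refer to the point $y$.

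As a derivation,
$$\nabla^\perp f_*\cdot\nabla=e^{-(2+\delta)\ell}\big(\cos2\varphi\,\partial_\ell-a\sin2\varphi\,\partial_\varphi\big).$$
Applying it to $-h$ gives
$$u_\infty\cdot\nabla f_*=\pi k\,e^{-\delta\ell}\big(1-2(1-a)c^2\big)\ge0 .$$

With $\xi=\ell-\ell'$ we have
$$G=\frac1{4\pi}\log\frac{\cosh\xi-\cos(\varphi+\varphi')}{\cosh\xi-\cos(\varphi-\varphi')}.$$
The product of numerator and denominator is
$$N=(c-c')^2+(\cosh\xi-1)(\cosh\xi+1-2cc'),$$
and
$$\partial_\ell G=-\frac{ss'\sinh\xi}{2\pi N},\qquad \partial_\varphi G=\frac{s'(c\cosh\xi-c')}{2\pi N}.$$

By symmetry and homogeneity we may assume $\ell=0$ and $\ell'=-\xi\le0$. The left side of (7), divided by $\pi k(x)k(y)$, is then
$$\kappa_\delta=\frac P{2N}+\big(1-2(1-a)c^2\big)+e^{\delta\xi}\big(1-2(1-a)c'^2\big),$$
where $P=e^{-\xi}P_1+e^{(1+\delta)\xi}P_2$ and
$$P_1=-(2c^2-1)\sinh\xi-2ac\,(c\cosh\xi-c'),$$
$$P_2=(2c'^2-1)\sinh\xi-2ac'(c'\cosh\xi-c).$$

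**The case $\delta=0$.** Expanding gives
$$P=-2N+2(1-\alpha)\cosh\xi\,\big(e^{-\xi/2}c-e^{\xi/2}c'\big)^2\ge-2N.$$
Hence $\kappa_0\ge-1+2(2\alpha-1)=4\alpha-3>0$. It remains to show $\kappa_\delta\ge\kappa_0-C\delta$, since then any sufficiently small $\delta>0$ will do.

**Small $\xi$.** The function $P$ is smooth in $(\xi,c,c',\delta)$. At $\xi=0$ it equals $-2a(c-c')^2$. At $c=c'$ it equals $\big((2+\delta)(2c^2-1)-2ac^2\big)\xi^2+O(\xi^3)$. Therefore
$$\partial_\delta P=(2-3s^2)\xi^2+O\big(\xi^3+\xi|c-c'|+(c-c')^2\big).$$
For $\xi\le\xi_0$ with $\xi_0$ small, Young's inequality gives
$$\partial_\delta P\ge-C\big(s^2\xi^2+(c-c')^2\big)\ge-CN,$$
where we used $2-2cc'\ge s^2$. The claim follows for $\xi\le\xi_0$.

**Large $\xi$.** For $\xi\ge\xi_0$ we have $N\gtrsim e^{2\xi}$ and $N=\frac14e^{2\xi}+O(e^\xi)$. Write $\kappa_\delta=A_1+e^{\delta\xi}A_2$ with
$$A_1=\frac{e^{-\xi}P_1}{2N}+1-2(1-a)c^2,\qquad A_2=\frac{e^{\xi}P_2}{2N}+1-2(1-a)c'^2 .$$
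Both are affine in $a$. Uniformly for $a\in[0,1]$ we have $A_1=O(1)$, and $A_2=O(e^{-\xi})$ because its leading terms cancel. Hence $\kappa_\delta-\kappa_0=O(\delta)$. ∎

## 5 Approximate sheets

Let $M$ be a large constant, fixed in Lemmas 5 and 6. Let $\epsilon>0$ be small and $L\ge1$. Vorticity is released at
$$p=\epsilon e^{i\Theta/2},$$
and $\Sigma$ denotes the segment from the corner to $p$. Set
$$w_\epsilon=\min\{1,(\epsilon/r)^\lambda\},\qquad k_\epsilon=(1+Mw_\epsilon)k .$$
Choose $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$, such that $\chi=1$ on $\{h\ge\epsilon^4,\ r\le1/\epsilon\}$ and $\chi=0$ on $\{h\le\epsilon^4/2\}$.

Let $g$ be smooth, concave and nondecreasing, equal to the identity on $[0,L]$ and constant on $[2L,\infty[$. Then $G_L=g(G)$ is smooth on $\Omega\times\Omega$, symmetric and dilation invariant, with $0\le G_L\le G$.

**Fixed point.** Consider the measures $\nu\ge0$ on $\operatorname{supp}\chi$ with
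$$\int k_\epsilon\,d\nu=1-\epsilon. \tag{8}$$
They form a convex weak-$*$ compact set. Given such a $\nu$, define
$$\psi=G_L\nu-h,\qquad u=-\nabla^\perp\psi,\qquad V=u-\mu x,$$
and solve
$$Y'(s)=(\chi V)(Y(s)),\qquad Y(0)=p,\qquad 0\le s<\infty .$$
Let $\bar\nu$ be the image of $\Gamma\beta e^{-\beta s}ds$ under $Y$, where $\Gamma>0$ is chosen so that $\chi\bar\nu$ satisfies (8). This is possible because $\chi(p)=1$.

The map $\nu\mapsto\chi\bar\nu$ is weak-$*$ continuous, by continuous dependence for ordinary differential equations. The Schauder–Tychonoff theorem yields a fixed point $\nu=\chi\bar\nu$, which we use from now on. Integration by parts in $s$ gives
$$\int V\cdot\nabla f\,d\nu=\beta\int\big(f-f(p)\big)\,d\bar\nu\qquad\text{for } f\in C^1(\Omega). \tag{9}$$

**Smoothed vorticity.** The function $\omega_y=-\Delta G_L(\cdot,y)$ is smooth and nonnegative, with support in $|\zeta-\zeta_y|\le h(y)/4$. The difference $G(\cdot,y)-G_L(\cdot,y)$ has compact support. Hence $G\omega_y=G_L(\cdot,y)$, and integrating a harmonic function against $\omega_y$ returns its value at $y$.

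It follows that (2) holds with the smooth compactly supported vorticity $\omega=\int\omega_y\,d\nu(y)$, and that
$$\omega(\Omega)\le\Gamma,\qquad I:=\int h\,d\omega=\int h\,d\nu,\qquad K:=\int k\,d\omega=\int k\,d\nu\le1 .$$

**The trajectory.** Since $\nabla\cdot V=-2\mu<0$, there are no closed orbits. So $Y$ is injective unless it is constant, which Lemma 6 excludes. The flux form of $V$ is $d\psi-\mu r^2d\theta$, so
$$d\psi=\mu r^2d\theta\quad\text{along }Y. \tag{10}$$

## 6 Estimates along the trajectory

All constants in this section are independent of $\epsilon$ and $L$.

### 6.1 Circulation and length

**Lemma 3.** *Let $Q\subset\{\rho\le r\le2\rho\}$ be compact and convex in the coordinate $\log x$, and let $Q'$ be its $1$-neighbourhood for the distance $d$. If the arc $Y[s_1,s_2]$ lies in $Q$ and has both endpoints on $\partial Q$, then*
$$\int_{s_1}^{s_2}|Y'|^2ds+\frac\mu2\big(|Y(s_2)|^2-|Y(s_1)|^2\big)\lesssim\rho^\lambda+\omega(Q').$$

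*Proof.* First, a simple arc in a compact convex set, with both endpoints on the boundary, subtends an angle of at most $4\pi$ at every point $z$ not on it. This is clear if $z$ is not an interior point of the set. Otherwise, prolong the arc by the two rays pointing away from $z$, and close it by an arc of a large circle centered at $z$. The result is a Jordan curve, which proves the claim.

Since $\chi\le1$, we have $\int|Y'|^2ds\le\int V\cdot dx$ along the arc. Moreover
$$V\cdot dx=\frac1{2\pi}\int\Big(d_x\arg\frac{\zeta_x-\zeta_z}{\zeta_x-\bar\zeta_z}\Big)d\omega(z)-d\Big(\operatorname{Re}\zeta+\frac\mu2r^2\Big).$$

Let $z\in Q'$ and $\eta=\lambda(\log x-\log z)$, so that $|\operatorname{Im}\eta|<\pi$. Then
$$\zeta_x-\zeta_z=\zeta_z\,\eta\int_0^1e^{t\eta}dt .$$
The argument of $\eta$ changes by at most $4\pi$ along the arc. The argument of the integral stays in $]-\pi,\pi[$, and that of $\zeta_x-\bar\zeta_z$ stays in $]0,\pi[$. So these $z$ contribute $O(\omega(Q'))$.

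For $z\notin Q'$ the argument is single-valued on $Q$, where $|\zeta_x-\bar\zeta_z|\ge|\zeta_x-\zeta_z|\gtrsim|\zeta_z|$. Its gradient with respect to $\log x$ is therefore $O(\rho^\lambda k(z))$. Since $K\le1$, these $z$ contribute $O(\rho^\lambda)$. So does $\operatorname{Re}\zeta$. ∎

**Lemma 4.** *Let $y=Y(s_0)$ and $0<d_1<d_2\le\frac14$. Suppose the first exit times $s_1,s_2>s_0$ from $D(y,d_1)$ and $D(y,d_2)$ are finite. Let $\Lambda$ be the length of $Y[s_1,s_2]$ for the distance $d$, and put*
$$J=|y|^\lambda+|y|^2+\omega(D(y,2)).$$
*Then*
$$\frac{|y|^2\Lambda^2}{s_2-s_1}\lesssim\int_{s_1}^{s_2}|Y'|^2ds\lesssim J\Big(1+\frac\Lambda{d_1}\Big). \tag{11}$$
*In particular, if $d_2=2d_1$, then*
$$|y|^2d_2^2\lesssim|y|^2d_2\Lambda\lesssim J\,(s_2-s_1). \tag{12}$$

*Proof.* The first inequality in (11) is Cauchy–Schwarz.

For the second, work in the coordinate $\log x$. Consider the lines that cross the segment from $y$ to $Y(s_1)$ orthogonally. By the coarea formula, one of them meets $Y[s_1,s_2]$ in at most $\Lambda/d_1$ points. Extend the arc backward to the last time before $s_1$ at which $Y$ is on this line. That time is later than $s_0$.

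The line cuts the extended arc into at most $1+\Lambda/d_1$ pieces. Each piece lies in the intersection of $\overline{D(y,d_2)}$ with a half-plane, and has its endpoints on the boundary of that set. Apply Lemma 3 to each piece.

If $d_2=2d_1$, then $\Lambda\ge d_1$, and (12) follows. ∎

### 6.2 Near the point of release

**Lemma 5.** *Let $M$ be sufficiently large. Suppose $Y$ passes through $y\in\Sigma$ and later leaves $D(y,\frac14)$. Let $x_a$ be its first point on $\partial D(y,a)$ after $y$. Then $\psi(x_a)\le-\epsilon h(x_a)$ for some $a\in\,]0,\frac14]$.*

*Proof.* We claim that, with $C$ independent of $M$,
$$\frac{G(x_a,z)}{h(x_a)}\le k(z)\Big(1+Cw_\epsilon(z)\Big(1+\log^+\frac1{|a-d(y,z)|}\Big)\Big).$$
If $d(y,z)\ge1$, then $|\zeta_{x_a}-\zeta_z|\gtrsim\max\{|\zeta_{x_a}|,|\zeta_z|\}$. Thus $|\zeta_z|/|\zeta_{x_a}-\zeta_z|\le1+Cw_\epsilon(z)$, and the claim follows from (1). If $d(y,z)<1$, then $w_\epsilon(z)$ and $h(x_a)k(z)$ are bounded below, and the claim follows from $d(x_a,z)\ge|a-d(y,z)|$.

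Integrate with respect to $\nu$ and average over $a$. For some $a$ we obtain
$$\frac{G_L\nu(x_a)}{h(x_a)}\le\int(1+Cw_\epsilon)k\,d\nu .$$
By (8) this is at most $1-\epsilon$ if $M\ge C$. ∎

**Lemma 6.** *If $M$ is sufficiently large and $\epsilon$ is small, then $Y$ leaves $D(p,\frac14)$, and*
$$\Gamma\lesssim\epsilon^{-1},\qquad \Gamma\psi(p)\lesssim\epsilon^{2\lambda},\qquad \sup|Y|\lesssim\epsilon^{-1/2}.$$

*Proof.* Let $\tau\le\infty$ be the first exit time from $D=D(p,\frac14)$. On $D$ we have $\chi=1$ and $k_\epsilon\gtrsim M\epsilon^{-\lambda}$. Hence
$$\Gamma(1-e^{-\beta\tau})\le C\epsilon^\lambda/M. \tag{13}$$

**The exit time is bounded.** In this step constants are independent of $M$. Suppose $\tau>\tau_0\ge1$. Then $\Gamma\le C\epsilon^\lambda/M$. Splitting the integral at $r=\epsilon$ gives $K\le1/M+\epsilon^{-\lambda}\Gamma\le C/M$.

Use (9) with $f(x)=f_1(x/\epsilon)$, where $f_1\in C_c^\infty(\Omega)$ is fixed so that $f=\theta$ on $D$. The right side of (9) and the term containing $\mu$ are $O(\Gamma)$.

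We have $u_\infty\cdot\nabla f\gtrsim\epsilon^{\lambda-2}$ on $D$ and $|u_\infty\cdot\nabla f|\lesssim\epsilon^{\lambda-2}$ everywhere. The mass outside $D$ is at most $\Gamma e^{-\beta\tau_0}$. So for $\tau_0$ large,
$$\int u_\infty\cdot\nabla f\,d\nu\ge c\,\epsilon^{\lambda-2}\Gamma .$$

The remaining term is $\frac12\iint g'(G)H_f\,d\nu\,d\nu$. The singularities in $H_{f_1}$ cancel on the diagonal, so $|H_{f_1}(x,y)|\lesssim k(x)+k(y)$. By scaling, the term is $O(\epsilon^{\lambda-2}\Gamma K)$.

Altogether $c\le C\epsilon^{2-\lambda}+C/M$, which is false for large $M$ and small $\epsilon$. We now fix $M$. Thus $\tau\lesssim1$, and (13) gives $\Gamma\tau\lesssim\epsilon^\lambda$.

**The three bounds.** At $y=p$ we have $J\lesssim\epsilon^\lambda$, because $K\le1$ and $k\gtrsim\epsilon^{-\lambda}$ on $D(p,2)$. So (12) gives $\tau\gtrsim\epsilon^{2-\lambda}$. Hence $\Gamma\lesssim\epsilon^{2\lambda-2}\le\epsilon^{-1}$.

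Take $x_a$ from Lemma 5 with $y=p$. Cut the arc from $p$ to $x_a$ at its first exits from the balls $D(p,2^{-j}a)$. On the $j$-th piece $|r^2-\epsilon^2|\lesssim\epsilon^22^{-j}a$. By (12), the integral of $|r^2-\epsilon^2|\,|d\theta|$ over that piece is at most $C\epsilon^\lambda$ times its duration. Summing and using (10),
$$\psi(p)\le\psi(p)-\psi(x_a)\lesssim\epsilon^2+\epsilon^\lambda\tau\lesssim\epsilon^\lambda\tau .$$
Therefore $\Gamma\psi(p)\lesssim\epsilon^{2\lambda}$.

Finally, if $Y$ reaches a radius $R\ge2\epsilon$, it crosses $Q=\{R/2\le r\le R\}$ outward. Lemma 3 gives
$$R^2\lesssim R^\lambda+\omega(\{r\ge R/6\}). \tag{14}$$
Since $\omega(\Omega)\lesssim\epsilon^{-1}$, this implies $R\lesssim\epsilon^{-1/2}$. ∎

### 6.3 The upstream wall

For $r>0$ let
$$A(r)=r^{-3\lambda}\int_{|\zeta|<2r^\lambda}|\psi|\,d^2\zeta .$$
Poincaré's inequality and conformal invariance of the Dirichlet integral give
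$$A(r)^2\lesssim r^{-2\lambda}\int_{|x|<4r}|u|^2dx. \tag{15}$$

**Lemma 7.** *For small $\epsilon$ and all $r>0$,*
$$q_0(r)\lesssim r^{\lambda-1}A(r)+r .$$

*Proof.* We work in the $\zeta$-plane at the wall point $b=r^\lambda$, and write $A=A(r)$.

**Localization.** Let $\omega'$ be the restriction of $\omega$ to $|\zeta-b|<\frac34b$. Testing $-\Delta\psi=\omega$ with $h$ times a cutoff gives $\int h\,d\omega'\lesssim b^2A$.

In this half-disc $\psi-G\omega'$ is harmonic and vanishes on the wall. By (1) its $L^1$ norm there is $O(b^3A)$. Reflection gives
$$|\psi-G\omega'|\lesssim Ah\qquad\text{for }|\zeta-b|\le b/2. \tag{16}$$
It therefore suffices to show that the normal derivative of $G\omega'$ at $b$,
$$T=\frac1\pi\int\frac{h}{|\zeta-b|^2}\,d\omega',$$
satisfies $T\lesssim A+r^{2-\lambda}$.

Let $\delta>0$ be the distance from $b$ to the trajectory in the $\zeta$-plane. Then $|\zeta-b|\ge\frac34\delta$ on $\operatorname{supp}\omega$. If $\delta\ge b/4$, we get $T\lesssim A$ directly.

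Otherwise choose $y=Y(s)$ with $|\zeta_y-b|<2\delta$, such that the segment $S$ from $b$ to $\zeta_y$ meets $Y[0,s]$ only at $y$. For $z\in\operatorname{supp}\omega$ we have $|\zeta_y-\bar\zeta_z|\le4|\zeta_z-b|$. So (1) and (16) give
$$\frac T{16}\le\frac{G\omega'(y)}{h(y)}\le\frac{\psi(y)}{h(y)}+CA .$$
It remains to prove $\psi(y)\lesssim r^{2-\lambda}h(y)$.

**Flux.** Let $y_0$ be the last point of $Y[0,s]$ on $\Sigma$. Since $\varphi(y)\le\pi/6$, the trajectory leaves $D(y_0,\frac14)$ between $y_0$ and $y$. Let $x_a$ be given by Lemma 5.

The arc from $y_0$ to $x_a$ is closed to a Jordan curve by an arc of $\partial D(y_0,a)$ and the part of $\Sigma$ from $e^{-a}y_0$ to $y_0$. The integral of $|x|^2d\theta$ over a positively oriented Jordan curve is twice the enclosed area. Hence by (10),
$$\psi(y_0)\le\psi(x_a)+C|y_0|^2\le-c\epsilon|y_0|^\lambda+C|y_0|^2\le0,$$
because $|y_0|\le\epsilon$ and $2-\lambda>1$.

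Now follow the wall from the corner to $b$, then $S$, then the trajectory backward to $y_0$, then $\Sigma$ to the corner. This is a positively oriented Jordan curve, so the integral of $d\psi-\mu|x|^2d\theta$ over it is negative. The wall and the trajectory contribute nothing. Thus
$$\psi(y)\le\psi(y_0)+\mu\int_S|x|^2d\theta\lesssim r^2\,\frac{h(y)}b,$$
as required. ∎

## 7 Uniform bounds

### 7.1 Choice of the blob size

By Lemma 6, $\bar\nu-\nu$ has mass $O(\epsilon^{-1})$ and is carried by $\{h\le\epsilon^4,\ r\lesssim\epsilon^{-1/2}\}$. Hence
$$\int h\,(1+r^2)\,d(\bar\nu-\nu)\lesssim\epsilon^2. \tag{17}$$

Take $f=\psi$ in (9). We have $V\cdot\nabla\psi=-\mu x\cdot\nabla\psi$. Also $\int x\cdot\nabla G_L\nu\,d\nu=0$, by symmetry and dilation invariance. So
$$\beta\int\psi\,d\bar\nu=\lambda\mu I+\beta\Gamma\psi(p).$$
Put $E_L=\iint G_L\,d\nu\,d\nu$ and $E=\int|u-u_\infty|^2dx=\int G\omega\,d\omega$. Since $G\omega_y\le G(\cdot,y)$, we have $E\le E_L$. Lemma 6 and (17) now give
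$$\beta E\le\beta E_L\le(\beta+\lambda\mu)I+C\epsilon. \tag{18}$$

For fixed $\epsilon$, the quantity $I$ and hence $E_L$ are bounded independently of $L$. Consequently
$$(\nu\otimes\nu)(\{G\ge T\})\le C_\epsilon/T\qquad\text{for }0<T\le L .$$
Thus small neighbourhoods of the diagonal have small measure as $L\to\infty$.

On compact sets $H_f$ is bounded, and it is Lipschitz away from the diagonal, with constants controlled by a local $C^2$ norm of $f$. Passing from $\nu$ to $\omega$ moves mass by a distance that tends to $0$ as $L\to\infty$. It follows that
$$\iint g'(G)H_f\,d\nu\,d\nu-\iint H_f\,d\omega\,d\omega\to0,$$
uniformly for $f$ in bounded subsets of $C^2_{\rm loc}(\Omega)$.

By (3) we can therefore fix $L=L(\epsilon)$ so large that replacing $\nu$ by $\omega$ changes each of the integrals of $f$, $x\cdot\nabla f$ and $u\cdot\nabla f$ by at most
$$\epsilon\,\sup_\Omega\,\min\{r,r^{-1}\}^3\big(|f|+|\nabla f|+|\nabla^2f|\big).$$
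This supremum is finite for every $f$ used below.

Write $o(1)$ for terms that vanish as $\epsilon\to0$ with $f$ fixed. Then (9) and (17) become
$$\int u\cdot\nabla f\,d\omega=\beta\int\big(f-f(p)\big)d\bar\nu+\mu\int x\cdot\nabla f\,d\omega+o(1), \tag{19}$$
$$\int f\,d\bar\nu=\int f\,d\omega+o(1)\qquad\text{if }|f|\le C_f\,h\,(1+r^2). \tag{20}$$

### 7.2 Energy

Let $f=F(r)\sin\varphi$, with $F$ smooth and nondecreasing, $F=0$ for $r\le1$ and $F=r^2$ for $r\ge2$. Then $f$ vanishes on the walls, and
$$x\cdot\nabla f\ge0,\qquad|\nabla^2f|\lesssim1,\qquad|u_\infty\cdot\nabla f|\lesssim h .$$
Apply (4) to $u-u_\infty$. There is no term from infinity, since $u-u_\infty=O(r^{-\lambda-1})$. With (18)–(20) we obtain
$$\int f\,d\omega\lesssim E+I+o(1)\lesssim I+1 .$$
For $\rho\ge2$ we have $h\le\rho^{\lambda-2}f+\pi\rho^{2\lambda}k$. Integrating this with a large fixed $\rho$ yields
$$I\lesssim1,\qquad E\lesssim1. \tag{21}$$

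### 7.3 Flux through an arc

Let $F(r)=F_1(r/\rho)$, where $F_1$ is smooth, equals $0$ on $[0,1]$ and $1$ on $[2,\infty[$, and has positive derivative in between. Let $n(\theta)$ be smooth, equal to $\theta^2/2$ near $0$ and to $(\Theta-\theta)^2/2$ near $\Theta$. Put
$$f_\rho=F+n(\theta)(r^2F''-rF').$$
On the walls $f_\rho=F$, and the Hessian of $f_\rho$ is $F''$ times the identity. So the coefficients of $B_{f_\rho}$ vanish on the walls. They are $O(\rho^{-2})$ and supported in $\rho\le r\le2\rho$.

The difference $f_\rho-F$ is supported in the same annulus, and
$$|f_\rho-F|+|x\cdot\nabla(f_\rho-F)|\lesssim\rho^\lambda k .$$
Since $x\cdot\nabla F\ge0$, equations (4), (19) and (20) give
$$\beta\,\bar\nu(\{r\ge2\rho\})+\frac12\int q_1^2F'dr\le\frac12\int q_0^2F'dr-\int B_{f_\rho}(u)\,dx+C\rho^\lambda+o(1). \tag{22}$$

For fixed $\rho$ the right side is bounded, by Lemma 7, (15) and (21). Hence, as $\epsilon\to0$, both $q_0$ and $q_1$ are bounded in $L^2_{\rm loc}(]0,\infty[)$, and
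$$\bar\nu(\{r\ge\rho\})+\omega(\{r\ge\rho\})\le C_\rho. \tag{23}$$
Now (14) improves to
$$\sup|Y|\lesssim1. \tag{24}$$

### 7.4 No concentration at the corner

Take $f=f_*$ from Proposition 2. Then $f_*(p)=0$. Since $2a\ge1$, we have $|f_*|+|x\cdot\nabla f_*|\lesssim h$ on bounded sets. So (19)–(21) and (24) give
$$\int u\cdot\nabla f_*\,d\omega\lesssim1 .$$
On the other hand $K\le1$ and $u_\infty\cdot\nabla f_*\ge0$. By (3) and (7),
$$\int u\cdot\nabla f_*\,d\omega\ge\frac12\iint H_{f_*}d\omega\,d\omega+K\int u_\infty\cdot\nabla f_*\,d\omega\gtrsim\rho^{-2\sigma}\Big(\int_{r<\rho}k\,d\omega\Big)^2 .$$
Therefore, uniformly in $\epsilon$,
$$\int_{r<\rho}k\,d\omega\lesssim\rho^\sigma\qquad\text{for all }\rho>0. \tag{25}$$

Since $\sigma<\lambda$, dyadic summation gives $\int k\min\{1,(\rho/r)^\lambda\}\,d\omega\lesssim\rho^\sigma$. The same holds for $\nu$, because the integrand varies by a bounded factor on each blob. Then (8) yields
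$$0\le1-K\lesssim\epsilon^\sigma. \tag{26}$$

Next write
$$\psi(x)=\int\big(G(x,y)-h(x)k(y)\big)\,d\omega(y)-(1-K)h(x).$$
By (1), treating $|\zeta_y|\ge4b$ and $|\zeta_y|<4b$ separately,
$$\int_{|\zeta_x|<2b}|G(x,y)-h(x)k(y)|\,d^2\zeta_x\lesssim b^3k(y)\min\{1,b/|\zeta_y|\}.$$
Consequently
$$A(r)\lesssim r^\sigma+\epsilon^\sigma. \tag{27}$$

### 7.5 Total circulation

Lemma 7, (27) and $\lambda\ge\frac12$ imply
$$\int_{\epsilon^9}^1q_0^2\,dr\lesssim1+\epsilon^{2\sigma}\log\frac1\epsilon\lesssim1 .$$

Let $f$ be $-r\cos(\Theta-\theta)$ times a radial cutoff that equals $1$ for $r\le1$ and $0$ for $r\ge2$. For $r\le1$ this function is linear. It is positive only at angles away from both walls, so $f=x\cdot\nabla f\lesssim h$ there. Also $f(p)>0$. Hence (17), (19), (21) and (23) give $\int u\cdot\nabla f\,d\omega\lesssim1$.

Apply (4) on $r>\epsilon^9$. On $\operatorname{supp}\omega$ we have $|\zeta|\gtrsim\epsilon^4\gg\epsilon^{9\lambda}$. So $|u|\lesssim r^{\lambda-1}$ on the arc $r=\epsilon^9$, and that arc contributes $O(1)$. The region $1\le r\le2$ contributes $O(1)$ by (21) and Section 7.3. For $r\le1$ we have $B_f=0$, and $\partial_rf=-1$ on the lee wall. We conclude that
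$$\int_{\epsilon^9}^1q_1^2\,dr\lesssim1 .$$

Seen from any point of $\operatorname{supp}\omega\cap\{r\le1\}$, the part $\epsilon^9<r<1$ of the walls has harmonic measure at least $\frac14$. Integrating the normal derivative of $G\omega=\psi+h$ over that part gives
$$\tfrac14\,\omega(\{r\le1\})\le2+\int_{\epsilon^9}^1(q_0+q_1)\,dr\lesssim1 .$$
Together with (23),
$$\omega(\Omega)\lesssim1. \tag{28}$$

## 8 Conclusion

We use Delort's theorem ([5]; see also [9, 19]) in the following form. Suppose divergence-free fields $u^n$ with nonnegative curl converge weakly in $L^2_{\rm loc}$ to $u$ on a planar open set. Then $u^n_1u^n_2\to u_1u_2$ and $(u^n_1)^2-(u^n_2)^2\to u_1^2-u_2^2$ in the sense of distributions.

*Proof of Theorem 1.* We now attach the index $\epsilon$ to the approximate quantities.

By (21), (24) and (28), along a sequence $\epsilon\to0$ the measures $\omega_\epsilon$ converge vaguely in $\Omega$ to a finite measure $\omega\geq0$ with bounded support. Moreover $u_\epsilon-u_\infty$ converges weakly in $L^2(\Omega)$, and $\psi_\epsilon$ converges strongly in $L^2$ on bounded subsets of the $\zeta$-half-plane. The limits $u,\psi$ satisfy (2), because the Green potential of a test function vanishes on the walls and at the corner.

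**The equation and (a).** For $f\in C_c^\infty(\Omega)$, formulas (4), (19) and (20) give (5) for $\omega_\epsilon,u_\epsilon$ up to $o(1)$. Delort's theorem yields (5) in the limit. The energy inequality follows from (18) by lower semicontinuity. The decay at infinity holds because $\omega$ is finite with bounded support.

**Proof of (b).** Away from the corner, $k$ is continuous and vanishes on the walls. So (25), (26) and (28) give
$$\int k\,d\omega=\lim K_\epsilon=1 .$$
In particular $\omega\ne0$. The two rates are the limits of (25) and (27).

**Proof of (c).** Parametrize by circulation:
$$Z_\epsilon(\gamma)=Y_\epsilon\Big(\frac1\beta\log\frac{\Gamma_\epsilon}\gamma\Big)\quad(\gamma\le\Gamma_\epsilon),\qquad Z_\epsilon(\gamma)=p\quad(\gamma>\Gamma_\epsilon).$$
Then $\bar\nu_\epsilon$ is the image of Lebesgue measure on $]0,\Gamma_\epsilon]$.

By (23) and (24), the quantity $J$ of Lemma 4 is at most $C_\rho$ for $|y|\ge\rho$. By (12), moving a distance $d\le\frac14$ from such a point takes a time at least $c_\rho d^2$. Since $\rho$ is arbitrary, the $Z_\epsilon$ are uniformly equicontinuous as functions of $\log\gamma$. A subsequence converges locally uniformly to a curve $Z$, which represents $\omega$ by (20).

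If $|Z(\gamma)|>2\rho$, then $|Z_\epsilon|\ge\rho$ on an interval of length at least $c_\rho\gamma$ for small $\epsilon$. By (23) this forces $\gamma\le C_\rho$. Hence $Z(\gamma)\to0$ as $\gamma\to\infty$.

For the $H^1$ bound, regard the curves as functions of $s=-\beta^{-1}\log\gamma$, and let $Z(s_*)\in\Omega$. Since the energy is finite, $\omega$ has no atoms. So $Z$ is not constant on any interval near $s_*$. We can therefore choose, in this order:

- $s_3>s_*$ and $d_2\in\,]0,\frac14]$ with $d(Z(s_3),Z(s_*))\ge3d_2$;
- $\eta>0$ such that, with $s_0=s_*-2\eta$, the curve stays within distance $d_2/2$ of $Z(s_0)$ on $[s_0,s_*+\eta]$;
- $d_1>0$ such that the curve reaches distance $2d_1$ from $Z(s_0)$ before time $s_*-\eta$.

Apply Lemma 4 with $y=Z_\epsilon(s_0)$. For small $\epsilon$ the exit times satisfy
$$s_0<s_1\le s_*-\eta<s_*+\eta\le s_2\le s_3 .$$
Then (11) bounds $\Lambda$, and hence $\int_{s_1}^{s_2}|\partial_sZ_\epsilon|^2ds$, uniformly in $\epsilon$. Thus $Z$ is $H^1$ near $s_*$.

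**Proof of (d).** Let $\epsilon\to0$ in (22). The coefficients of $B_{f_\rho}$ are continuous and vanish on the walls, so Delort's theorem and (21) allow passage to the limit in that term. For the term with $q_0$ use Lemma 7 and the strong convergence of $\psi_\epsilon$, and then apply (15) to the limit. The result is
$$\omega(\{r>2\rho\})\lesssim\rho^{-2}\int_{r<8\rho}|u|^2dx+\rho^2+\rho^\lambda .$$
Letting $\rho\to0$ proves the first claim.

Finally, suppose $\omega$ vanishes near the corner. Then $\psi$ extends by reflection to a harmonic function near $\zeta=0$. By (6) its gradient in $\zeta$ vanishes there, so $|u|=O(r^{2\lambda-1})$. For $\Theta<2\pi$ this tends to $0$, which contradicts the first claim. ∎
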